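\documentclass[oneside, 12pt]{amsart}
\usepackage{amssymb, amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ideala}{\mathfrak{a}}
\newcommand{\maxid}{\mathfrak{m}}
\newcommand{\primid}{\mathfrak{p}}
\newcommand{\idealq}{\mathfrak{q}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title{Linear forms on the absolute integral closure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the absolute integral closure $R^+$ of an $F$-finite noetherian
domain $R$ admits a non-zero linear form $R^+\ra R$. The same holds for domains
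of finite type over any field of characteristic $p>0$, which answers a question
of Datta, Murayama and Smith. If $R$ is regular and $F$-finite, then $R^+$ is
even a free $R$-module. For domains with an $F$-finite residue field, the
existence of such a form is equivalent to excellence. In contrast, we construct
a Frobenius split regular local ring that is not excellent. Its dimension is
three, the smallest possible.
\end{abstract}

\maketitle
\tableofcontents

%===========================================================
\section*{Introduction}

A regular noetherian domain $R$ is a direct summand in each of its finite
extensions. This was proved by Hochster \cite{Hochster 1973} for rings
containing a field, and by Andr\'e \cite{Andre 2018} in general. To obtain the
same conclusion for all integral extensions, one has to split the inclusion of
$R$ into its \emph{absolute integral closure} $R^+$, the integral closure in an
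algebraic closure of $\Frac(R)$. If $R$ contains the rational numbers,
normalized traces do this. If $R$ is complete local, Matlis duality does it.
In general, there is no obvious way to make the retractions for the various
finite extensions compatible with each other.

From now on, all rings have prime characteristic $p>0$. Here Hochster and Huneke
\cite{Hochster; Huneke 1992} showed that $R^+$ is flat over $R$ whenever $R$ is
regular. However, a flat module need not have any non-zero linear form. Following
Hochster \cite{Hochster 1994}, one calls a module $M$ over a domain $R$
\emph{solid} if $\Hom_R(M,R)\neq 0$. The domain is called \emph{$F$-solid} if
$R^{1/p}$ is solid, and \emph{$F$-finite} if $R^{1/p}$ is a finite $R$-module.
Both Frobenius split domains and domains with solid $R^+$ are $F$-solid.

These conditions are tied to excellence. Kunz \cite{Kunz 1976} proved that
$F$-finite noetherian rings are excellent. Datta and Smith
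\cite{Datta; Smith 2018} showed that a noetherian domain with $F$-finite field of
fractions is excellent if and only if it is $F$-solid. Without the assumption on
the field of fractions, there are excellent discrete valuation rings that are not
$F$-solid, by work of Datta and Murayama \cite{Datta; Murayama 2023}.

A systematic study was undertaken by Datta, Murayama and Smith \cite{DMS}. They
proved that solidity of $R^+$ forces $R$ to be japanese, and that $F$-solid
Dedekind domains are excellent. For Gorenstein domains, they described the values
of linear forms on $R^+$ in the complete local case, and on a graded analogue of
$R^+$ in the graded case. They raised the question whether $R^+$ is solid for
rings that are not complete, and pointed out that this is unknown already for
polynomial rings over fields. They also found Frobenius split noetherian domains
that are not excellent. All local rings of these examples are excellent, so it
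remained undecided whether a Frobenius split noetherian \emph{local} ring must
be excellent.

In this paper we settle both problems. We prove that \emph{$R^+$ is solid for
every $F$-finite noetherian domain} (Theorem \ref{solid}), and for every domain
essentially of finite type over a field or a complete local noetherian ring.
In consequence, the regular rings in these classes are direct summands of all
their integral extensions. Moreover, the flatness theorem of Hochster and Huneke
can be sharpened: \emph{if $R$ is regular and $F$-finite, then $R^+$ is a free
$R$-module} (Theorem \ref{free}). This also holds for polynomial rings over
arbitrary fields of characteristic $p$.

A linear form on $R^+$ is an element in the inverse limit of the modules
$\Hom_R(S,R)$, where $S$ runs through the finite extensions. For the analogous
system of canonical modules, Blickle, Schwede and Tucker \cite{BST 2015} showed
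that the images stabilize, building on work of Huneke and Lyubeznik
\cite{Huneke; Lyubeznik 2007}. Such a statement suffices when the ring is
countable. Over an uncountable index set, however, even a system of non-zero
groups with surjective transition maps may have trivial limit. We overcome this
by turning the finiteness theorem of Blickle and B\"ockle
\cite{Blickle; Boeckle 2011} for Cartier modules into a compactness property.

Concerning excellence, the answer depends on the residue fields. \emph{If a
noetherian domain has at least one $F$-finite residue field, then excellence,
$F$-solidity and solidity of $R^+$ are equivalent} (Theorem \ref{equivalence}).
For arbitrary residue fields, the formal fibers of an $F$-solid local domain are
still geometrically Frobenius split, but they can be singular. Indeed,
\emph{there is a three-dimensional regular local ring $R$ that is not excellent,
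although $R^{1/p}$ is a free $R$-module} (Theorem \ref{example}).

Section \ref{solid modules} collects elementary facts on solid modules. Section
\ref{cartier modules} contains the compactness property, which is applied to
$R^+$ in Section \ref{solidity}. Freeness is established in Section
\ref{regular rings}. We turn to excellence and formal fibers in Section
\ref{excellence}, and give the counterexample in Section \ref{counterexample}.

%===========================================================
\section{Solid modules}
\label{solid modules}

For a module $M$ over a ring $R$, we write $F_*^eM$ for the same group, with
$r\in R$ acting through $r^{p^e}$. Linear maps $\varphi:F_*M\ra N$ are thus the
additive maps with $\varphi(r^pm)=r\varphi(m)$. The ring $R$ is \emph{$F$-finite}
if $F_*R$ is finitely generated, and \emph{Frobenius split} if some linear map
$F_*R\ra R$ sends $1$ to $1$. Frobenius split rings are reduced. For domains we
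identify $F_*R$ with $R^{1/p}$. If $q$ is a power of $p$, then $\ideala^{[q]}$
denotes the ideal generated by the $q$-th powers of the elements of $\ideala$.

Over a noetherian domain, every finitely generated module of positive rank is
solid. In particular, $F$-finite noetherian domains are $F$-solid. The following
permanence properties are essentially contained in \cite{Hochster 1994},
Section 2. We include the short proofs.

\begin{lemma}
\label{permanence}
Let $R$ be a noetherian domain.
\begin{enumerate}
\item If $M$ is a solid $R$-module and $\primid\subset R$ is a prime ideal, then
$M/\primid M$ is solid over $R/\primid$.
\item If a noetherian $R$-algebra $B$ is solid, then $B/\idealq$ is solid for some
prime ideal $\idealq\subset B$ lying over the zero ideal of $R$.
\item Let $R\subset B$ be an integral extension of domains, and $\lambda:B\ra R$
be a non-zero linear form. Then $\lambda$ vanishes on no non-zero ideal of $B$,
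and every solid $B$-module is solid over $R$.
\item If $R\subset B$ is a finite extension of domains, then every $B$-module that
is solid over $R$ is solid over $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The module $M$ surjects onto an ideal $\ideala\neq 0$. By the Nakayama Lemma
over $R_\primid$, the finitely generated $R/\primid$-module
$\ideala/\primid\ideala$ has positive rank. It is therefore solid, and it is a
quotient of $M/\primid M$.

(ii) Choose ideals $0=B_0\subset\ldots\subset B_n=B$ with
$B_i/B_{i-1}\simeq B/\idealq_i$ for prime ideals $\idealq_i$. Given a non-zero
form $\lambda$ on $B$, take the smallest $i$ with $\lambda(B_i)\neq 0$. Then
$B/\idealq_i$ is solid. Solid modules are faithful, so $\idealq_i$ lies over zero.

(iii) A non-zero ideal of $B$ contains a non-zero $r\in R$, and
$\lambda(rB)=r\lambda(B)\neq 0$. For the second statement, apply this to the
image of a non-zero $B$-linear form.

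(iv) We have $\Hom_R(M,R)=\Hom_B(M,\Hom_R(B,R))$. The $B$-module $\Hom_R(B,R)$ is
finitely generated, and torsion-free by (iii). Hence it embeds into some $B^n$.
\end{proof}

%===========================================================
\section{Inverse limits of Cartier modules}
\label{cartier modules}

In this section, $R$ is an $F$-finite noetherian ring. By a \emph{Cartier module}
we mean a finitely generated $R$-module $M$ endowed with a linear map
$\kappa:F_*M\ra M$. Homomorphisms are required to commute with $\kappa$, and
\emph{Cartier submodules} are the submodules $N$ with $\kappa(N)\subset N$. We
rely on the following result of Blickle and B\"ockle
(\cite{Blickle; Boeckle 2011}, Proposition 2.14 and Theorem 4.6). Its first part
goes back to Gabber (\cite{Gabber 2004}, Lemma 13.1).

\begin{theorem}
\label{finiteness}
For every Cartier module $M$, the following holds:
\begin{enumerate}
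\item The chain $M\supset\kappa(M)\supset\kappa^2(M)\supset\ldots$ is stationary.
\item The Cartier submodules $N\subset M$ with $\kappa(N)=N$ satisfy the
descending chain condition.
\end{enumerate}
\end{theorem}

Write $\sigma(M)$ for the stable value of the chain in (i), and consider the
abelian group
$$
M^\flat=\{(m_0,m_1,\ldots)\mid m_e\in M \text{ and } \kappa(m_{e+1})=m_e\}.
$$
All entries of such a sequence lie in $\sigma(M)$, and $\kappa$ is surjective on
this submodule. Thus $M^\flat=\sigma(M)^\flat$, and the projection $M^\flat\ra M$
to the initial entry has image $\sigma(M)$. By part (i) and the Mittag-Leffler
Lemma for sequences, the functor $M\mapsto M^\flat$ is exact.

Let us call a subset of $M^\flat$ \emph{linear} if it is a coset $m+N^\flat$ for
some Cartier submodule $N\subset M$. Note that linear subsets are non-empty.

\begin{lemma}
\label{linear subsets}
A non-empty intersection of two linear subsets is linear. Images and non-empty
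preimages of linear subsets under homomorphisms of Cartier modules are linear.
Every non-empty downward directed family of linear subsets in $M^\flat$ has a
smallest member.
\end{lemma}

\begin{proof}
Exactness gives $N_1^\flat\cap N_2^\flat=(N_1\cap N_2)^\flat$, as well as
$h(N^\flat)=h(N)^\flat$ and $h^{-1}(N^\flat)=h^{-1}(N)^\flat$ for homomorphisms
$h$. This yields the first two assertions. An inclusion
$N_1^\flat\subset N_2^\flat$ holds if and only if $\sigma(N_1)\subset\sigma(N_2)$.
By Theorem \ref{finiteness} (ii), the subgroups $N^\flat$ therefore satisfy the
descending chain condition, and so do their cosets. Our family thus has a minimal
member, which is the smallest one by directedness.
\end{proof}

So linear subsets behave like closed sets in a compact space. The next proof
follows the pattern of Bourbaki's criterion for non-empty inverse limits
(\cite{Bourbaki}, Chapter III, \S7, No.\ 4). The point is that the index set may
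have any cardinality.

\begin{proposition}
\label{compactness}
Let $h_{ij}:M_j\ra M_i$, $i\leq j$ be an inverse system of Cartier modules,
indexed by a directed set with smallest element $0$. Then there is an index $j$
such that the image of $\varprojlim M_i\ra M_0$ contains $h_{0j}(\sigma(M_j))$.
\end{proposition}

\begin{proof}
By Lemma \ref{linear subsets}, there is an index $j$ for which
$h_{0j}(M_j^\flat)$ is smallest. Let $m$ be an element of this set. It suffices
to lift $m$ to $\varprojlim M_i^\flat$, because the assertion then follows by
passing to initial entries.

Consider the families $X=(X_i)$ of linear subsets $X_i\subset M_i^\flat$ with
$$
X_0=\{m\}\quad\text{and}\quad h_{in}(X_n)\subset X_i\ \text{ for all } i\leq n,
$$
ordered by termwise inclusion. The preimages $h_{0i}^{-1}(m)$ are non-empty by
the choice of $j$, so they form such a family. For any chain of families, the
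termwise intersection is again a family, by the last assertion of Lemma
\ref{linear subsets}. Zorn's Lemma provides a minimal family $X$.

We claim that each $X_l$ is a singleton. The sets $h_{ln}(X_n)$, $n\geq l$ have a
smallest member, so they have a common element $y\in X_l$. For every index $i$,
the sets
$$
h_{in}\bigl(X_n\cap h_{ln}^{-1}(y)\bigr)\subset X_i,\qquad n\geq i,l
$$
are linear, and decrease as $n$ grows. Let $X'_i$ be the smallest of them. Given
$i\leq i'$, we may compute $X'_i$ and $X'_{i'}$ with the same $n$, which shows
$h_{ii'}(X'_{i'})=X'_i$. Thus $X'$ is a family contained in $X$, and
$X'_l=\{y\}$. Minimality gives $X_l=\{y\}$. These singletons constitute the
desired element of $\varprojlim M_i^\flat$.
\end{proof}

Our Cartier modules will arise as duals. A \emph{Frobenius module} is an
$R$-module $S$ with an additive map $F:S\ra S$ satisfying $F(rs)=r^pF(s)$. Fix a
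linear map $\varphi:F_*R\ra R$. If $S$ is a finitely generated Frobenius module,
then $S^\vee=\Hom_R(S,R)$ becomes a Cartier module via
\begin{equation}
\label{dual structure}
\kappa(\lambda)=\varphi\circ\lambda\circ F.
\end{equation}
Indeed, $\kappa(\lambda)$ is $R$-linear, and $\kappa(r^p\lambda)=r\kappa(\lambda)$.
Restriction to an $F$-stable submodule is a homomorphism of Cartier modules. Every
$R$-algebra is a Frobenius module with $F(s)=s^p$, and for $S=R$ we obtain the
Cartier module $R$ with $\kappa=\varphi$.

%===========================================================
\section{Solidity of the absolute integral closure}
\label{solidity}

We come to the first main result.

\begin{theorem}
\label{solid}
For every $F$-finite noetherian domain $R$, the module $R^+$ is solid.
\end{theorem}

\begin{proof}
Choose a non-zero $\varphi:F_*R\ra R$. The finite $R$-subalgebras $S\subset R^+$
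form a directed set with smallest element $R$. Their duals form an inverse system
of Cartier modules by \eqref{dual structure}, with limit $\Hom_R(R^+,R)$.
According to Proposition \ref{compactness}, there is some $S$ such that the image
of the restriction map $\Hom_R(R^+,R)\ra R^\vee=R$ contains the image of
$\sigma(S^\vee)$.

Write $\sigma(S^\vee)=\kappa^e(S^\vee)$, and let $\ideala$ be the image of
$S^\vee\ra R$. The image of $\sigma(S^\vee)$ is then $\varphi^e(\ideala)$. Since
$S$ is solid, there are $\lambda\in S^\vee$ and $s\in S$ with $\lambda(s)\neq 0$.
The form $x\mapsto\lambda(sx)$ shows that $\ideala\neq 0$. By Lemma
\ref{permanence} (iii), the map $\varphi$ sends non-zero ideals to non-zero
ideals. Hence $\varphi^e(\ideala)\neq 0$.
\end{proof}

The ground fields of algebraic geometry need not be $F$-finite. They are handled
by a special case of the $\Gamma$-construction of Hochster and Huneke
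(\cite{Hochster; Huneke 1994}, Section 6), which was used in \cite{DMS} to
produce forms on $R^{1/p}$.

\begin{corollary}
\label{finite type}
Let $R$ be a domain essentially of finite type over a complete local noetherian
ring, for instance over a field. Then $R^+$ is solid.
\end{corollary}

\begin{proof}
By Cohen's Structure Theorem, we may take $A=k[[x_1,\ldots,x_n]]$ as ground ring.
Consider the local ring
$$
A'=\bigcup_{e\geq 0}k^{1/p^e}[[x_1,\ldots,x_n]].
$$
The ring $k^{1/p^\infty}[[x_1,\ldots,x_n]]$ is faithfully flat over each term of
this union, hence over $A'$. So $A'$ is noetherian. It is integral over $A$, and
it is $F$-finite, since the monomials with exponents $<p$ generate $F_*A'$.
Applying a $k$-linear retraction $k^{1/p^\infty}\ra k$ to the coefficients, we
get an $A$-linear retraction $A'\ra A$.

It follows that $B=R\otimes_AA'$ is noetherian and $F$-finite, and is integral
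and solid over $R$. Lemma \ref{permanence} (ii) yields a residue class domain $C$
of $B$ that contains $R$ and is solid over $R$. We may identify $C^+$ with $R^+$.
This module is solid over $C$ by the Theorem, and thus over $R$ by Lemma
\ref{permanence} (iii).
\end{proof}

A noetherian domain $R$ is called \emph{split $F$-regular} if for every $c\neq 0$
there is some $e\geq 1$ and a linear map $\psi:F_*^eR\ra R$ with $\psi(c)=1$.
Regular domains have this property if they are $F$-finite
(\cite{Hochster; Huneke 1989}, Theorem 3.1), or essentially of finite type over a
complete local noetherian ring (\cite{DMS}, Theorem 3.1.1).

\begin{corollary}
\label{direct summand}
Let $R$ be a noetherian domain that is $F$-finite, or essentially of finite type
over a complete local noetherian ring. If $R$ is regular, or merely split
$F$-regular, then $R$ is a direct summand of every integral extension ring.
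\end{corollary}

\begin{proof}
Take a non-zero form $\lambda:R^+\ra R$. After composing with a multiplication
map, we may assume that $c=\lambda(1)$ is non-zero. Choose $\psi:F_*^eR\ra R$ with
$\psi(c)=1$. Then $s\mapsto\psi(\lambda(s^{p^e}))$ is an $R$-linear retraction of
$R^+$. Any integral extension $R\subset T$ admits a homomorphism of $R$-algebras
$T\ra R^+$, as one sees by dividing out a prime ideal that lies over zero.
\end{proof}

%===========================================================
\section{Regular rings}
\label{regular rings}

Now suppose that $R$ is an $F$-finite regular noetherian domain. In order to
determine the module structure of $R^+$, we use the theory of Raynaud and Gruson
(\cite{Raynaud; Gruson 1971}, Part II, \S2).

An inverse system $(M_i)$ satisfies the \emph{Mittag-Leffler condition} if for
each $i$ the images of $M_j\ra M_i$ become constant for large $j$. A module
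$T=\varinjlim T_i$, written as a filtered colimit of finitely presented modules,
is a \emph{Mittag-Leffler module} if the system $\Hom_R(T_i,N)$ satisfies this
condition for every module $N$. For each fixed $N$, this does not depend on the
choice of the $T_i$. If $T$ is flat, it suffices to check the case $N=R$. Indeed,
by Lazard's Theorem we may take the $T_i$ free, and then
$\Hom_R(T_i,N)=T_i^\vee\otimes_RN$.

We need two properties of flat Mittag-Leffler modules (loc.\ cit., 2.1.6, 2.2.1
and 2.2.2): \emph{every countable subset lies in a countably generated pure
submodule, and every countably generated pure submodule is projective.} Here a
submodule of a flat module is pure if and only if the quotient is flat.

Let us call a Frobenius module $T$ \emph{admissible} if it is flat over $R$, the
map $F:T\ra T$ is bijective, and $T$ is the union of its finitely generated
$F$-stable submodules. For any submodule $S\subset T$, the map $F$ then induces an
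isomorphism $F^{-1}(S)\ra F_*S$. Since $R$ is $F$-finite, $F^{-1}(S)$ is finitely
or countably generated whenever $S$ is. The next statement is a version of the
stabilization theorem in \cite{BST 2015}.

\begin{proposition}
\label{mittag-leffler}
Every admissible Frobenius module $T$ is a Mittag-Leffler module.
\end{proposition}

\begin{proof}
We have to check the Mittag-Leffler condition for the system $(S^\vee)$, where
$S\subset T$ runs through the finitely generated $F$-stable submodules. This can
be done on the members of a finite covering of $\Spec(R)$ by principal open sets,
and admissibility is preserved by localization. The dualizing module
$\Hom_R(F_*R,R)$ of the regular ring $F_*R$ is invertible. So we may assume that
it is freely generated over $F_*R$ by some element $\varphi$. By adjunction, the
map
\begin{equation}
\label{duality}
\Hom_R(N,R)\lra\Hom_R(F_*N,R),\quad\lambda\longmapsto\varphi\circ\lambda
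\end{equation}
is then bijective for every module $N$. We use this $\varphi$ to regard the
$S^\vee$ as Cartier modules.

The submodule $F^{-1}(S)$ is finitely generated and $F$-stable, and contains $S$.
By \eqref{duality}, its linear forms are precisely the maps
$\varphi\circ\lambda\circ F$ with $\lambda\in S^\vee$. So the restriction map
$F^{-1}(S)^\vee\ra S^\vee$ has image $\kappa(S^\vee)$. By induction,
$F^{-e}(S)^\vee\ra S^\vee$ has image $\kappa^e(S^\vee)$.

Now fix $S_0$. For $S\supset S_0$, let $N_S$ be the image of
$S^\vee\ra S_0^\vee$. By Theorem \ref{finiteness}, the downward directed family
$\sigma(N_S)$ has a smallest member $\sigma(N_{S_1})=\kappa^e(N_{S_1})$. Put
$S_2=F^{-e}(S_1)$. For all $S\supset S_2$ we get
$$
N_{S_2}=\sigma(N_{S_1})\subset\sigma(N_S)\subset N_S\subset N_{S_2}.
$$
Thus the images are constant from $S_2$ on.
\end{proof}

Flat Mittag-Leffler modules are in general far from projective. What helps in our
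situation is that admissibility passes to suitable quotients. This permits a
d\'evissage in the manner of Kaplansky \cite{Kaplansky 1958}.

\begin{proposition}
\label{projective}
Every admissible Frobenius module $T$ is projective over $R$.
\end{proposition}

\begin{proof}
Call a submodule $U\subset T$ \emph{good} if it is pure and $F(U)=U$. The quotient
$T/U$ is then admissible. The union of a chain of good submodules is good, and
the preimage of a good submodule of $T/U$ is good in $T$.

Each $s\in T$ lies in a good submodule that is projective. To see this, set
$U_0=Rs$. By Proposition \ref{mittag-leffler}, we can inductively choose
countably generated pure submodules $U_{n+1}$ containing $U_n$, $F(U_n)$ and
$F^{-1}(U_n)$. Their union is good and countably generated, hence projective.

We now define an ascending chain of good submodules $T_\alpha\subset T$, indexed
by ordinals. Start with $T_0=0$, and take unions at limit ordinals. If
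$T_\alpha\neq T$, apply the preceding paragraph to the admissible module
$T/T_\alpha$. This gives a good submodule $T_{\alpha+1}$ for which
$T_{\alpha+1}/T_\alpha$ is non-zero and projective. For reasons of cardinality,
the chain reaches $T$. Each inclusion $T_\alpha\subset T_{\alpha+1}$ splits, so
$T$ is isomorphic to the direct sum of the projective modules
$T_{\alpha+1}/T_\alpha$.
\end{proof}

\begin{theorem}
\label{free}
For every $F$-finite regular noetherian domain $R$, the module $R^+$ is free.
\end{theorem}

\begin{proof}
The module $R^+$ is flat, by Hochster and Huneke (\cite{Hochster; Huneke 1992},
6.7). Its Frobenius map is bijective, and it is the union of its finite
subalgebras. So it is admissible, and projective by Proposition \ref{projective}.
We may assume that $R$ is not a field. Then $R^+$ is not noetherian, because the
$p^e$-th roots of a non-zero non-unit of $R$ generate a strictly ascending chain
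of ideals. In particular, the $R$-module $R^+$ is not finitely generated. By Bass
(\cite{Bass 1963}, Corollary 4.5), a projective module over a noetherian domain
that is not finitely generated must be free.
\end{proof}

\begin{corollary}
Let $R$ be a smooth integral algebra over an arbitrary field $k$ of
characteristic $p$, for example $k[x_1,\ldots,x_n]$. Then $R^+$ is a free
$R$-module.
\end{corollary}

\begin{proof}
The ring $C=R\otimes_kk^{1/p^\infty}$ is regular and $F$-finite. It is free and
purely inseparable over $R$. Hence it is a domain with $C^+=R^+$, and the Theorem
applies to $C$.
\end{proof}

%===========================================================
\section{Excellence and formal fibers}
\label{excellence}

In this section we examine what the existence of linear forms says about the ring.
When $\primid=0$, the equivalence of (i), (ii) and (iv) in the following result is
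due to Datta and Smith \cite{Datta; Smith 2018}. We write $k(\primid)$ for the
residue field at $\primid$.

\begin{theorem}
\label{equivalence}
Let $R$ be a noetherian domain such that $k(\primid)$ is $F$-finite for some prime
ideal $\primid$. Then the following are equivalent:
\begin{enumerate}
\item The ring $R$ is excellent.
\item The ring $R$ is $F$-finite.
\item The module $R^+$ is solid.
\item The ring $R$ is $F$-solid.
\end{enumerate}
If $R$ is regular, these conditions hold if and only if $R^+$ is a free module.
\end{theorem}

\begin{proof}
According to Kunz (\cite{Kunz 1976}, Theorem 2.5 and Corollary 2.6), $F$-finite
noetherian rings are excellent, and excellent local rings with $F$-finite residue
field are $F$-finite. In particular, (ii) implies (i). If (i) holds, then
$R_\primid$ and hence $K=\Frac(R)$ are $F$-finite. The integral closure of $R$ in
$K^{1/p}$ is finite over $R$ and contains $R^{1/p}$, which gives (ii). The
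implication (ii) $\Rightarrow$ (iii) is Theorem \ref{solid}. If (iii) holds, some
form on $R^+$ is non-zero at $1$, and its restriction to $R^{1/p}$ gives (iv).

Suppose (iv), and let $\varphi:F_*R\ra R$ be non-zero. The ring
$R_\primid/\primid^{[p]}R_\primid$ is artinian with $F$-finite residue field, so
the vector space $F_*R\otimes_Rk(\primid)$ has finite dimension. Choose
$b_1,\ldots,b_n\in F_*R$ that span it, and consider the linear map
$$
F_*R\lra R^n,\quad c\longmapsto(\varphi(cb_1),\ldots,\varphi(cb_n)).
$$
Let $c$ be in the kernel, and let $\ideala\subset R$ be the image of the form
$b\mapsto\varphi(cb)$. The induced surjection
$F_*R\otimes k(\primid)\ra\ideala\otimes k(\primid)$ kills all $b_i$, so its
target vanishes. The Nakayama Lemma gives $\ideala_\primid=0$, whence $\ideala=0$.
By Lemma \ref{permanence} (iii), we have $c=0$. Thus $F_*R$ embeds into $R^n$, and
(ii) holds. The last assertion follows from Theorem \ref{free}.
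\end{proof}

Without the assumption on a residue field, (i) does not imply (iv), by
\cite{Datta; Murayama 2023}. In the opposite direction, the following remains true:

\begin{proposition}
\label{formal fibers}
Let $R$ be a local noetherian ring that is Frobenius split, or an $F$-solid
domain. Then $\hat{R}\otimes_RL$ is Frobenius split, for every prime ideal
$\primid\subset R$ and every finite field extension $k(\primid)\subset L$. In
particular, $R$ is universally japanese.
\end{proposition}

\begin{proof}
Set $A=R/\primid$. The algebra $F_*R\otimes_RA=F_*(R/\primid^{[p]})$ is solid over
$A$. This follows by reducing a splitting modulo $\primid$ in the first case, and
from Lemma \ref{permanence} (i) in the second. Its only prime ideal over zero is
$\primid/\primid^{[p]}$, so $A$ is $F$-solid by part (ii) of that lemma.

Choose a finite $A$-subalgebra $B\subset L$ with field of fractions $L$. Then
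$B^{1/p}$ is finite and hence solid over $A^{1/p}$. By parts (iii) and (iv) of the
lemma, it is solid over $A$, and then over $B$. So there is a linear map
$\varphi:F_*B\ra B$ with $d=\varphi(1)\neq 0$. It sends $(\maxid_R^n)^{[p]}B$ into
$\maxid_R^nB$, and therefore extends by continuity to a linear map
$F_*\hat{B}\ra\hat{B}$, where $\hat{B}=\hat{R}\otimes_RB$. It further extends to
the localization $\hat{B}\otimes_BL=\hat{R}\otimes_RL$. There $d$ is invertible,
and $d^{-1}\varphi$ is a Frobenius splitting.

It follows that the formal fibers of $R$ are geometrically reduced. For local
noetherian rings, this is equivalent to being universally japanese
(\cite{EGA IVb}, 7.6.4 and 7.7.2).
\end{proof}

\begin{corollary}
\label{dimension two}
Every $F$-solid regular local ring $R$ of dimension at most two is excellent.
\end{corollary}

\begin{proof}
Since $R$ is local and universally catenary, we only have to show that its formal
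fibers are geometrically regular (\cite{EGA IVb}, 7.8.3). Over a non-zero prime,
the formal fiber has dimension zero and is geometrically reduced, which suffices.

Let $K=\Frac(R)$. The generic formal fiber $C=\hat{R}\otimes_RK$ is a regular
domain of dimension at most one. Let $K\subset L$ be a finite purely inseparable
extension, say $L^q\subset K$ with $q=p^e$. By the Proposition, $C'=C\otimes_KL$
has a Frobenius splitting $\psi$. So $C'$ is reduced, and it is a domain because
$C'^q\subset C$. The splitting extends to $\Frac(C')$. If $z\in\Frac(C')$ is
integral over $C'$, then $z^q\in C$ by normality of $C$, and hence
$z=\psi^e(z^q)\in C'$. Thus $C'$ is normal of dimension at most one, and therefore
regular.
\end{proof}

%===========================================================
\section{A non-excellent Frobenius split ring}
\label{counterexample}

Proposition \ref{formal fibers} allows a formal fiber to have an ordinary double
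point. We now show that this occurs. The ring is of the type used by Nagata
(\cite{Nagata 1962}, Appendix) and Rotthaus \cite{Rotthaus 1977} to produce bad
formal fibers, and we deduce that it is noetherian from a flatness statement, as
in the work of Heinzer, Rotthaus and Wiegand \cite{HRW 1997}. To control
$R^{1/p}$, we let the coefficients of the defining power series form a $p$-basis
of the residue field.

Take indeterminates $t,x,y$ and $\alpha_n,\beta_n$ for $n\geq 1$, and consider the
regular local ring
$$
B=\FF_p(\alpha_1,\beta_1,\alpha_2,\beta_2,\ldots)[t,x,y]_{(t,x,y)}.
$$
It contains the elements
$$
u=x-t\alpha_1,\quad v=y-t\beta_1,\quad
a_n=\alpha_n-t\alpha_{n+1},\quad b_n=\beta_n-t\beta_{n+1},
$$
and $t,u,v$ form a regular system of parameters. Modulo $t$, the $a_n,b_n$ reduce
to the $\alpha_n,\beta_n$. Hence $B$ contains the field
$k=\FF_p(a_1,b_1,a_2,b_2,\ldots)$, and $B/tB=k[x,y]_{(x,y)}$. Once $t$ is
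inverted, the above substitution is triangular and can be solved for the
$\alpha_n,\beta_n$. Therefore $t,x,y,u,v$ are algebraically independent over $k$,
and
\begin{equation}
\label{localization}
\text{$B[1/t]$ is a localization of $D[u,v]$, where $D=k[t^{\pm1},x,y]$.}
\end{equation}

Put $f=uv$. For $n\geq 0$, the polynomials
$$
u_n=x-\sum_{i=1}^na_it^i=u+t^{n+1}\alpha_{n+1},\qquad
v_n=y-\sum_{i=1}^nb_it^i=v+t^{n+1}\beta_{n+1}
$$
belong to $k[t,x,y]$, and $z_n=(f-u_nv_n)/t^n$ belongs to $B$. Let
$$
R_0=k[t,x,y,z_0,z_1,\ldots]\subset B,
$$
and define $R$ as the localization of $R_0$ at the prime ideal
$R_0\cap\maxid_B$. We have $f=z_0+xy\in R_0$ and $R_0[1/t]=D[f]$. Thus $R[1/t]$ is
a localization of $D[f]$.

\begin{lemma}
\label{noetherian}
The extension $R\subset B$ is faithfully flat, with $R/t^nR=B/t^nB$ for all $n$.
The ring $R$ is a three-dimensional regular local noetherian ring, and
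$\hat{R}=\hat{B}$.
\end{lemma}

\begin{proof}
The element $z_n-tz_{n+1}=(u_{n+1}v_{n+1}-u_nv_n)/t^n$ lies in $tk[t,x,y]$. So
$z_n\in tR_0$, and $k[x,y]\ra R_0/tR_0$ is surjective. It is also injective, as
one sees by mapping to $B/tB$. Localizing gives $R/tR=B/tB$. Since $t$ is a
regular element in both rings, we get $R/t^nR=B/t^nB$ by induction.

It also follows that $B\otimes^L_RR/tR=R/tR$. Consequently the groups
$\Tor_i^R(B,M)$, $i\geq 1$ vanish if $tM=0$, and then also if every element of $M$
is killed by a power of $t$. They vanish for $R[1/t]$-modules as well, by
\eqref{localization} and because $D[u,v]$ is free over $D[uv]$. For arbitrary $M$,
the kernel and cokernel of $M\ra M[1/t]$ are $t$-power torsion, and the long exact
sequences give $\Tor_1^R(B,M)=0$. So the local homomorphism $R\ra B$ is faithfully
flat, and $R$ is noetherian. It is regular of dimension three because $R/tR$ is
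regular of dimension two. The statement on completions follows from
$R/t^nR=B/t^nB$.
\end{proof}

\begin{lemma}
\label{contraction}
We have $(u,v)B\cap R=fR$.
\end{lemma}

\begin{proof}
Since $f\equiv xy$ modulo $t$, the elements $t,f$ form a regular sequence in $R$.
So $R/fR$ embeds into $(R/fR)[1/t]$, which is a localization of $D$. The ring
$B/(u,v)$ is a discrete valuation ring with uniformizer $t$, and by
\eqref{localization} its field of fractions is a localization of $D$, too. Hence
$R/fR\ra B/(u,v)$ is injective.
\end{proof}

In the next proof we study $F_*R$ through the relative Frobenius map of a
faithfully flat extension, a technique found in Datta, Epstein and Tucker
\cite{DET}.

\begin{theorem}
\label{example}
The three-dimensional regular local ring $R$ is not excellent, and the module
$F_*R$ is free. In particular, $R$ is Frobenius split.
\end{theorem}

\begin{proof}
By Lemma \ref{contraction}, the prime ideal $\idealq=(u,v)$ of $\hat{R}=\hat{B}$
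lies over $fR$. The formal fiber over $fR$ thus has the local ring
$\hat{B}_\idealq/(uv)$, which is not regular. So $R$ is not excellent.

Consider the $B$-linear map
$$
\rho:B\otimes_RF_*R\lra F_*B,\quad b\otimes r\longmapsto b^pr.
$$
The target is free, because $B$ is a localization of a polynomial ring over
$\FF_p$. The element $t$ acts injectively on the source, because $B$ is flat over
$R$. Modulo $t$, the map $\rho$ becomes $F_*(R/t^pR)\ra F_*(B/t^pB)$, which is
bijective by Lemma \ref{noetherian}.

Since $F_*$ commutes with localization, $\rho[1/t]$ is obtained by localizing
$$
D[u,v]\otimes_{D[f]}F_*(D[f])\lra F_*(D[u,v]).
$$
Let $(d_\nu)$ be a basis of the free $D$-module $F_*D$. The left-hand side has
the basis $1\otimes d_\nu f^i$, and the right-hand side has the basis
$d_\nu u^iv^j$, where $0\leq i,j<p$. As $f^i=u^iv^i$, the first basis is mapped
bijectively onto a part of the second. So $\rho[1/t]$ is injective, with free
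cokernel.

We conclude that $\rho$ is injective. By the Snake Lemma, $t$ acts bijectively on
its cokernel $Q$, so $Q$ is a free $B[1/t]$-module. Now $B[1/t]=B[Z]/(tZ-1)$ has
projective dimension at most one over $B$. The exact sequence
$$
0\lra B\otimes_RF_*R\lra F_*B\lra Q\lra 0
$$
thus shows that $B\otimes_RF_*R$ is projective. Projectivity descends along
faithfully flat ring homomorphisms (\cite{Raynaud; Gruson 1971}, see also
\cite{Stacks}, Tag 05A9), and projective modules over local rings are free
\cite{Kaplansky 1958}. Hence $F_*R$ is free. The element $1$ does not lie in
$\maxid_RF_*R=\maxid_R^{[p]}$, so one of its coordinates is a unit. This gives a
Frobenius splitting.
\end{proof}

By Corollary \ref{dimension two}, there is no regular example of smaller
dimension. There is, however, a normal one:

\begin{corollary}
The ring $A=R/fR$ is a two-dimensional normal local noetherian domain that is
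split $F$-regular, and whose completion has two irreducible components.
\end{corollary}

\begin{proof}
By Lemma \ref{contraction}, the ring $A$ is a domain. It is Cohen--Macaulay, the
localization $A[1/t]$ is regular, and $A/tA=k[x,y]_{(x,y)}/(xy)$ is reduced. So
$A$ is normal by Serre's Criterion. Its completion is $\hat{B}/(uv)$.

Let $c\in R\smallsetminus fR$. By Lemma \ref{contraction}, we have
$c\notin(t^q,u,v)B$ for some $q=p^e$ with $e\geq 1$. Since $t,u,v$ is a regular
sequence, it follows that $cf^{q-1}\notin(t^q,u^q,v^q)B$, and thus
$cf^{q-1}\notin\maxid_R^{[q]}$. The module $F_*^eR$ is free by the Theorem, so
some linear map $\psi:F_*^eR\ra R$ sends $cf^{q-1}$ to $1$. The map
$r\mapsto\psi(f^{q-1}r)$ preserves the ideal $fR$. It therefore induces a linear
map $F_*^eA\ra A$ that sends $c$ to $1$.
\end{proof}

One implication in Theorem \ref{equivalence} is left open for local rings with
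arbitrary residue field: If a local noetherian domain is $F$-solid, is its
absolute integral closure solid?

%===========================================================
\end{document}
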